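\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\av}[1]{\langle #1\rangle}
\let\eps\varepsilon
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Rm}{Rm}
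\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}
\title{Random Matching on Manifolds and the Total Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the geometry of a closed Riemannian manifold $M$ of dimension $d\ge4$ and unit volume enters the expected quadratic cost of transporting its volume measure to $n$ independent uniform points. The leading term does not depend on $M$. For $d=4$ we show that the next term is
\begin{equation*}
\frac{\log n}{192\pi^2 n}\int_M\Scal\;,
\end{equation*}
and we also identify the term of order $1/n$. For $d\ge5$ the next term is a universal multiple of $n^{-4/d}\int_M\Scal$.

In particular, the zeta function formula that was predicted for flat tori and for surfaces fails on curved four-manifolds. The proof describes the transport problem by local models which agree with it up to a finite precision, and obtains the curvature term as a local counterterm.
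\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the effect of curvature on the random matching problem. Let $M$ be a closed connected Riemannian manifold of dimension $d$ and unit volume, let $y_1,\dots,y_n$ be independent uniform points on $M$, and set
\begin{equation}\label{e:cost}
E_M(n)=\E\,W_2^2\Big(\Vol,\frac1n\sum_{i=1}^n\delta_{y_i}\Big)\;,
\end{equation}
where $W_2$ is the quadratic Wasserstein distance. Linearising the Monge--Amp\`ere equation, as proposed by Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS14}, turns \eqref{e:cost} into the divergent series $\frac1n\sum_k\Lambda_k^{-1}$ over the non-zero Laplace eigenvalues. Write $K_M$ for the constant term in the Laurent expansion of $\sum_k\Lambda_k^{-s}$ at $s=1$. For flat tori of dimension $d\ge3$, the argument of \cite{CLPS14} predicts that the first correction to the leading order is $K_M/n$. For curved surfaces, Benedetto, Caglioti, Caracciolo, D'Achille, Sicuro and Sportiello \cite{BCC21} conjectured that
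\begin{equation}\label{e:conj}
E_M(n)-E_{M'}(n)=\frac{K_M-K_{M'}}{n}+o\Big(\frac1n\Big)\;.
\end{equation}
They expected the finite size correction to be determined by the spectrum in higher dimensions too, and left that problem open.

We solve it for the cost \eqref{e:cost} in all dimensions $d\ge4$. Let $\cS_M=\int_M\Scal$ be the total scalar curvature. Theorem~\ref{thm:main} states that the following holds with constants $\beta_d$, $\gamma_d$ and $\kappa>0$ which depend only on $d$.
\begin{itemize}
\item If $d=4$, then
\begin{equation}\label{e:main4}
E_M(n)=\frac{\beta_4}{\sqrt n}+\frac{\cS_M}{192\pi^2}\,\frac{\log n}{n}+\frac{K_M+\gamma_4\cS_M}{n}+O(n^{-1-\kappa})\;.
\end{equation}
Thus \eqref{e:conj} holds for two four-manifolds if and only if $\cS_M=\cS_{M'}$. For instance, the cost on the round sphere exceeds the cost on a flat torus by $(\frac{\sqrt6}{24\pi}+o(1))\frac{\log n}{n}$.
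\item If $d\ge5$, then
\begin{equation}\label{e:main5}
E_M(n)=\beta_d\,n^{-2/d}+\gamma_d\,\cS_M\,n^{-4/d}+O(n^{-4/d-\kappa})\;.
\end{equation}
The same expansion holds almost surely for the random cost.
\end{itemize}
Since $\cS_M$ is a coefficient of the heat trace, these corrections are indeed determined by the spectrum.

Our starting point is the theory of singular SPDEs on manifolds due to Hairer and Singh \cite{HS23}, which builds on \cite{Hai14}. Two of its principles are used here. First, local models on a manifold need to be compatible only up to a finite precision. Second, a covariant regularisation produces counterterms which are local expressions in the curvature, so that the geometry first appears two orders below the leading divergence. In \cite{HS23} this gives a logarithmic multiple of the scalar curvature for the $\phi^3_4$ equation. The matching problem is not perturbative at the scale of the distance between points, so the theorems of \cite{HS23} do not apply to it. We implement the two principles in three steps.
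\begin{enumerate}
\item Near each point we compare the solution with that of a flat problem built from the same sample points.
\item We show that a localised cost, after subtraction of its linearisation, is determined by the local geometry to a precision strictly higher than two.
\item We deduce that to this precision it is an affine function of the curvature tensor. Only the scalar curvature survives averaging over frames.
\end{enumerate}

Let us comment on earlier work. The order of the cost in dimension two goes back to \cite{AKT84}. Its leading constant was found in \cite{AST19}, with refinements in \cite{AG19,GHO23} and other exponents in \cite{AGGT26}; see also \cite{Xu26} for a recent discussion of \eqref{e:conj}. For $d\ge3$, the existence of the leading constant on the cube is due to \cite{BB13,DSS13,GT21}, and the role of boundary conditions is studied in \cite{HW26}. The fluctuations of the cost on flat tori are the subject of \cite{FM26,Fen26}. We know of no earlier result on the second term of the mean cost on a curved manifold of dimension $d\ge3$.

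Several of our tools have well known sources. The use of the heat semigroup comes from \cite{AST19}, and the identity \eqref{e:weak} is a form of the quasi-orthogonality used in \cite{GHO21,GHO23}. The iteration in Section~\ref{sec:models} follows the large-scale regularity theory of homogenisation \cite{AL87}, which was brought to optimal transport in \cite{GHO21} and developed for differences of solutions in \cite{AFK21}. It relies on affine functions being exact solutions of the linearised equation, a fact familiar from finite volume schemes \cite{EGH00}. That entropic regularisation changes a semi-discrete cost only at second order is known from \cite{ANS22}.

\begin{remark}
We do not compute $\gamma_d$, and for $d\ge5$ we do not prove that it is non-zero. We also do not treat dimensions $d\le3$, or the matching of two independent samples. The continuous marginal is used in an essential way in \eqref{e:grad}.
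\end{remark}

\subsection*{Outline of the article}
Section~\ref{sec:setting} fixes the geometric setting, and Section~\ref{sec:reg} introduces the problem at a positive temperature $\tau$. Sections~\ref{sec:models}, \ref{sec:coherence} and~\ref{sec:counter} carry out the three steps above. The last of these loses a large power of $\tau^{-1}$, while the first is uniform in $\tau$. This uniformity allows us to remove the regularisation in Section~\ref{sec:cost}, where the main theorem is proved. Two estimates on the potentials are deferred to Section~\ref{sec:bounds}.

\section{Geometric Setting: Manifolds in Microscopic Units}\label{sec:setting}

From now on $d\ge4$, and manifolds are dilated so that the sample has density close to one. Fix a finite set $\mathcal G_0$ of closed connected $d$-manifolds of unit volume which contains the round sphere and the flat torus $\TT=\RR^d/\mathbb Z^d$.

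\begin{definition}
A bounded family consists of $\mathcal G_0$ and of tori $(\TT,e^h)$, where $h$ ranges over a bounded set of smooth functions with values in the trace-free symmetric matrices. We require $\|h\|_{C^2}$ to be so small that the injectivity radius of $e^h$ is at least $1/3$.

A manifold of size $L$ is a member of a bounded family with its metric multiplied by $L^2$. A function $\chi$ is smooth at scale $r$ if $|\nabla^k\chi|\le C_kr^{-k}$ for a given sequence $(C_k)_{k\ge0}$.
\end{definition}

Note that all metrics $e^h$ have the same volume form. Constants $C$ may depend on the family and on the sequence $(C_k)$, and $L$ is always large. We write $\dd$ for the Riemannian distance, $B_r$ for the centred Euclidean ball, and $\Delta=\Div\nabla$.

\begin{definition}
A sample on a manifold of size $L$ consists of $N$ independent uniform points $y_i$, where $N$ is either a fixed number in $[L^d/2,2L^d]$ or has the law $\Bin(n,L^d/n)$ for an integer $n\ge L^d$. In the second case, which includes $N=n=L^d$, the sample is called standard. We set $\lambda=L^d/N$.
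\end{definition}

We write $X\prec Y$ or $X=O_\prec(Y)$ if $\mathbb P(|X|>L^\eps Y)\le C_{\eps,D}L^{-D}$ for all $\eps,D>0$. A quantity which is $O_\prec(L^{-D})$ for every $D$ is \emph{negligible}. All parameters and all random variables that we integrate are bounded by a power of $L$, and quantities attached to an empty sample are set to zero. Hence $\prec$ passes to integrals and expectations. Sizes that occur together are bounded by powers of each other, so $\prec$ has the same meaning for each of them.

For a standard sample, $\lambda-1\prec L^{-d/2}\le L^{-2}$. We also recall from \cite{BH84} that
\begin{equation}\label{e:TV}
d_{\mathrm{TV}}\big(\Bin(n,q),\mathrm{Poisson}(nq)\big)\le q\;.
\end{equation}

\subsection{Heat kernel bounds}
Let $P_t=e^{t\Delta}$ and $G_t(z,x)=\int_t^\infty(P_s(z,x)-L^{-d})\,ds$. The usual Gaussian bounds and the short time expansion, c.f.\ \cite[Chapter~2]{BGV04}, give for $1\le t\le L^2$
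\begin{align}
|\nabla_z^j\nabla_x^kG_t(z,x)|&\le C\big(\sqrt t+\dd(z,x)\big)^{2-d-j-k}\;,\label{e:green}\\
|f-P_tf|(z)&\le C\int\dd(z,x)^{1-d}e^{-\dd(z,x)^2/Ct}\,|\nabla f(x)|\,dx\;,\label{e:mollify}\\
P_t(x,x)&=(4\pi t)^{-d/2}\big(1+\tfrac t6\Scal(x)+O(t^2L^{-4})\big)\;.\label{e:diag}
\end{align}
For $t\ge L^2$ one has $|P_t(z,x)-L^{-d}|\le CL^{-d}e^{-t/CL^2}$. Set $\|f\|_r^2=\sup_zr^{-d}\int_{B(z,r)}|f|^2$. If the kernel of an operator $\mathcal K$ is bounded by $k(\dd(z,x))$ with $k$ non-increasing, then
\begin{equation}\label{e:young}
\|\mathcal Kf\|_r\le C\|f\|_r\int_0^{CL}k(s)s^{d-1}\,ds\;.
\end{equation}
Indeed, by superposition it is enough to consider averages over balls of a fixed radius $s$. For these one uses Jensen's inequality if $s\le r$, and a covering by balls of radius $r$ otherwise.

\subsection{The linearised problem}
Let $\Phi=-\sum_iG_1(\cdot,y_i)$. The summands are centred and bounded, and their variances add up to $O(\log L)$ because $d\ge4$. By Bernstein's inequality and a union bound,
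\begin{equation}\label{e:Phi}
\|\Phi\|_\infty\prec1\;,\qquad\text{while}\qquad\Delta\Phi=\sum_iP_1(\cdot,y_i)-NL^{-d}\;.
\end{equation}
For a smooth function $\chi$ consider the quadratic form
$$Q_\chi(F)=-\frac12\int\chi F\Delta F-\frac14\int F^2\Delta\chi\;.$$
Integration by parts shows that, with $V=F'-F$,
\begin{equation}\label{e:polar}
Q_\chi(F)-Q_\chi(F')=\frac12\int(F+F')\big(\Div(V\nabla\chi)+\chi\Delta V\big)\;.
\end{equation}
For a standard sample, $\E Q_\chi(\Phi)$ equals
\begin{equation}\label{e:defL}
\cL(\chi):=\tfrac12\Tr\big(\chi\,e^{2\Delta}(-\Delta)^{-1}\big)-\tfrac14\Tr\big((\Delta\chi)\,e^{2\Delta}\Delta^{-2}\big)\;,
\end{equation}
where inverses are taken on functions of mean zero. By \eqref{e:diag} there is a dimensional constant $c_d$ such that, for $\chi$ smooth at scale $L$,
\begin{equation}\label{e:Lflat}
\cL(\chi)=c_d\int\chi+O(L^{d-2}\log L)\;.
\end{equation}

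\subsection{Volume preserving charts}
\begin{lemma}\label{lem:chart}
Each orthonormal frame at $p\in M$ determines a volume preserving chart $\Xi_p:B_{L/C}\to M$ centred at $p$. The construction is local in the metric, and a rotation of the frame rotates the chart. The matrix $\Xi_p^*g$ is smooth at scale $L$ and
$$\log(\Xi_p^*g)(z)=\Omega(\Rm_p)(z)+O(|z|^3L^{-3})\;.$$
Here $\Rm_p$ is the curvature tensor in the given frame, and $\Omega$ is a universal linear map into the homogeneous quadratic polynomials with trace-free symmetric values.
\end{lemma}

\begin{proof}
Let $J(w)$ be the volume density in normal coordinates and $F(w)=d\int_0^1J(tw)t^{d-1}dt$. The map $w\mapsto F(w)^{1/d}w$ has Jacobian $F+\frac1dw\cdot\nabla F=J$. Let $\Xi_p$ be its inverse followed by $\exp_p$. The Taylor series of $J$ and of the metric in normal coordinates have no linear terms, and their quadratic terms are linear in $\Rm_p$. This gives the expansion.
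\end{proof}

\section{The Regularised Transport Problem}\label{sec:reg}

Fix $\iota\in(0,1/9]$ such that all members of $\mathcal G_0$ have injectivity radius at least $3\iota$. Let $\vartheta(s)\le s$ be smooth and non-decreasing, equal to $s$ for $s\le\iota^2$ and constant for $s\ge4\iota^2$. We use the smooth cost $c(x,y)=\frac12L^2\vartheta(\dd(x,y)^2/L^2)$, which is comparable to $\dd^2$, and set $Y(x,y)=-\nabla_xc(x,y)$. For nearby points, $c=\frac12\dd^2$ and $Y=\exp_x^{-1}y$.

Given $\tau\in(0,2]$, with $\tau^{-1}$ at most a power of $L$, let
$$\cF_\tau=\min\int\sum_i\pi_i(x)\big(c(x,y_i)+\tau\log\pi_i(x)\big)\,dx\;,$$
where the minimum runs over $\pi_i\ge0$ with $\sum_i\pi_i=1$ and $\int\pi_i=\lambda$. To $\psi\in\RR^N$ we associate
\begin{equation}\label{e:gibbs}
\phi(x)=-\tau\log\sum_ie^{(\psi_i-c(x,y_i))/\tau}\;,\qquad\pi_i(x)=e^{(\phi(x)+\psi_i-c(x,y_i))/\tau}\;.
\end{equation}
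Modulo constants, the function $\psi\mapsto\int\phi+\lambda\sum_i\psi_i$ has a negative definite Hessian and tends to $-\infty$ at infinity. Its maximum equals $\cF_\tau$, and at the maximum \eqref{e:gibbs} is the minimiser. We call the corresponding pair $(\phi,\psi)$, normalised by $\int\phi=0$, the \emph{potentials}. Note that $\phi(x)+\psi_i\le c(x,y_i)$.

\begin{definition}
The local cost and its renormalised mean are
$$\cD(\chi)=\lambda^{-1}\int\chi\phi+\sum_i\chi(y_i)\psi_i\;,\qquad\cR(\chi)=\E\cD(\chi)-\cL(\chi)\;.$$
\end{definition}

We have $\cD(1)=\cF_\tau/\lambda$. If the metric and $\tau$ are multiplied by the same constant, then so is $\cD$.

For functions $f,f'$ of $x$ and of a sample point, write $\av f(x)=\sum_i\pi_i(x)f(x,y_i)$ and
$$\Gamma(f,f')=\frac{\av{ff'}-\av f\av{f'}}{\tau}=\frac1{2\tau}\sum_{i,j}\pi_i\pi_j(f_i-f_j)(f'_i-f'_j)\;.$$
We set $\Gamma(f)=\Gamma(f,f)$, $\mm=\tr\Gamma(Y,Y)$ and $\Sigma=\av{Y\otimes Y}$. Differentiating \eqref{e:gibbs} gives
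\begin{equation}\label{e:grad}
\nabla\phi=-\av Y\;,\qquad\nabla\av f=\av{\nabla_xf}+\Gamma(f,Y)\;.
\end{equation}
For a smooth function $f$ on $M$ let $\qq_f(x,y)=f(y)-f(x)-\nabla f(x)\cdot Y(x,y)$. The constraints and \eqref{e:grad} show that the potentials satisfy
\begin{equation}\label{e:weak}
\lambda\sum_if(y_i)-\int f=\int\phi\,\Delta f+\int\av{\qq_f}\;.
\end{equation}
In particular, for $t\ge1$,
\begin{equation}\label{e:rep}
P_t\phi(z)=\lambda P_{t-1}\Phi(z)+\int\av{\qq_{G_t(z,\cdot)}}\;.
\end{equation}
The following bound is proved in Section~\ref{sec:apriori}.

\begin{prop}\label{prop:apriori}
One has $\|\phi\|_\infty+\max_i|\psi_i|\prec1$, uniformly in $\tau$.
\end{prop}

\begin{remark}\label{rem:range}
Let $\ell=L^\eps$ with $\eps>0$ arbitrary. By Proposition~\ref{prop:apriori}, $\pi_i(x)$ is negligible when $\dd(x,y_i)\ge\ell$; we say that $\pi$ has \emph{short range}. Hence every ball of radius $\ell$ contains at least one and at most $C\ell^d$ sample points. It follows that the kernel \eqref{e:gibbs} has short range for any $\psi\prec1$ and any cost comparable to $\dd^2$. We omit negligible terms from now on, so that our identities only involve pairs at distance less than $\ell$.
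\end{remark}

\begin{lemma}\label{lem:cacc}
Consider a short range kernel \eqref{e:gibbs} for a smooth cost such that $|\nabla_xc|\le C\dd$, $|\nabla_x^2c|\le C$, and $y\mapsto\nabla_xc(x,y)$ is uniformly bi-Lipschitz on $B(x,\ell)$. Then
\begin{equation}\label{e:mass}
\Gamma(f)\le C\Lip(f)^2\,\mm\;,\qquad\int_{B(z,1)}\mm\prec1\;,
\end{equation}
where $\Lip(f)$ is the Lipschitz constant of $f(x,\cdot)$ on $B(x,\ell)$.

Let furthermore $r$ be at least a positive power of $L$, and let $u\in\RR^N$, $b=b(x,y_i)$ and $\nu\in\RR$ satisfy $\int\Gamma(f,u-b)=\nu\sum_if_i$ for all $f\in\RR^N$ supported in $B(z,r)$. Then
\begin{equation}\label{e:cacc}
\int_{B(z,r/2)}\Gamma(u)\prec r^{-2}\sum_{y_i\in B(z,r)}u_i^2+\int_{B(z,r)}\Gamma(b)+\nu^2r^{d+2}\;.
\end{equation}
The same holds if $\Gamma$ and $\mm$ are averaged over a family of such kernels.
\end{lemma}

\begin{proof}
The first bound in \eqref{e:mass} follows from the bi-Lipschitz property. For the second, \eqref{e:grad} gives $\mm=\Div\av Y+\av{\Delta_xc}$, which we integrate against a cut-off at scale one.

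Let $\omega$ be a cut-off which equals $1$ on $B(z,2r/3)$ and is supported in $B(z,3r/4)$, and take $f=\omega^2u$. Put $m_{ij}=(\omega_i^2+\omega_j^2)/2$. By Young's inequality, $(f_i-f_j)(u_i-u_j-b_i+b_j)$ is at least
$$\tfrac12m_{ij}(u_i-u_j)^2-Cm_{ij}(b_i-b_j)^2-C(\omega_i-\omega_j)^2(u_i^2+u_j^2)\;.$$
We multiply by $\pi_i\pi_j/2\tau$, sum and integrate, and bound the last term by \eqref{e:mass}. Together with $|\nu u_i|\le r^{-2}u_i^2+\nu^2r^2$ this gives \eqref{e:cacc}.
\end{proof}

\section{Local Models and Their Precision}\label{sec:models}

Let $M$ have size $L$ and carry a standard sample. Fix a smooth cut-off $\theta_0$ which equals $1$ on $B_{1/4}$ and is supported in $B_{1/3}$.

\begin{definition}
Let $p\in M$, choose a frame at $p$, and let $L^{1/10}\le R\le L/\log L$. Pull back the sample points in $\Xi_p([-R/2,R/2)^d)$ to the torus $\RR^d/R\mathbb Z^d$. With the flat metric we obtain the flat model $\TT_{p,R}$. With the metric $e^{h_p(\cdot/R)}$, where
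$$h_p(w)=\theta_0(w)\log(\Xi_p^*g)(Rw)\;,$$
we obtain the curved model $M_{p,R}$.
\end{definition}

Both models are manifolds of size $R$ with a standard sample, and we give them the same temperature as $M$. The law of $\TT_{p,R}$ does not depend on the geometry of $M$ or on $p$. The manifolds $M$ and $M_{p,R}$ are isometric on $B_{R/4}$. We identify points through $\Xi_p$ and mark objects of the flat model by a superscript $0$.

\begin{prop}\label{prop:flat}
The solutions on $M$ and on $\TT_{p,\rho}$ satisfy, uniformly in $\tau$,
\begin{equation}\label{e:stress}
\rho^{-d/2}\int_{B_{\sqrt\rho/2}}|\Sigma-\Sigma^0|\prec\rho^{-1/2}\;.
\end{equation}
Moreover, for every small $\eta>0$ there is a random affine function $A$ such that
\begin{equation}\label{e:jet}
|A(0)|+\rho|\nabla A|+\rho^2\max_{|y_i|\le L^\eta}|\psi_i-\psi_i^0-A(y_i)|\prec L^{C\eta}\;,
\end{equation}
where $C$ depends only on $d$.
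\end{prop}

The proof is deterministic once we know that the potentials are $O_\prec(1)$ and that $\lambda-\lambda^0\prec\rho^{-2}$. When we apply \eqref{e:jet} we absorb $L^{C\eta}$ into $\prec$. This is legitimate, since $\eta$ is arbitrary and our conclusions do not involve $A$.

The proof uses an exact symmetry of the flat problem. Let $A$ be affine with gradient $v$. Replacing $\psi^0$ by $\psi^0+A$ replaces $\pi^0(x)$ by $\pi^0(x+v)$, and $\phi^0(x)$ by $\phi^0(x+v)-A(x)-|v|^2/2$. The constraints therefore still hold locally. We call the result a \emph{tilt} of the flat solution, and we say that it is admissible on $B_r$ if $\sup_{B_r}|A|\prec1$.

\begin{lemma}\label{lem:step}
Let $L^\eta\le r\le\rho/8$, and let $(\phi^0,\psi^0)$ now denote a tilt which is admissible on $B_r$. Set $u=\psi-\psi^0$ and
$$\mathsf N^2=r^{-d}\sum_{|y_i|\le r}u_i^2\;,\qquad\eps_r=r^2/\rho^2\;,\qquad\mathsf E=\mathsf N/r+\eps_r\;.$$
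Then $r^{-d}\int_{B_{r/2}}|\Sigma-\Sigma^0|\prec\mathsf E$, and there is a harmonic function $H$ on $B_{r/4}$ such that
$$r^{-d}\int_{B_{r/4}}H^2\prec(\mathsf N+\eps_r)^2\;,\qquad r^{-d}\sum_{|y_i|\le r/8}|u_i-H(y_i)|^2\prec\mathsf E^2\;.$$
\end{lemma}

\begin{proof}
We work in the chart and set $k=c-c^0$. By Lemma~\ref{lem:chart} and the geodesic equation, nearby points of $B_{2r}$ satisfy
$$|k|+|\nabla k|\prec\eps_r\;,\qquad|Y-(y-x)|\prec\eps_r/r\;,\qquad|\nabla^2k|=o(1)\;.$$
For $s\in[0,1]$ let $\av\cdot_s$ and $\Gamma_s$ belong to the kernel \eqref{e:gibbs} built from $\psi^0+su$ and $c^0+sk$. Lemma~\ref{lem:cacc} applies to these kernels. Put $\Gamma=\int_0^1\Gamma_s\,ds$, define $\mm$ likewise, and let $\ee=\Gamma(u-k)$. Differentiating in $s$, we find
\begin{equation}\label{e:interp}
\av f_1-\av f_0=\Gamma(f,u-k)\;,\qquad U:=\phi^0-\phi=\int_0^1\av{u-k}_s\,ds\;.
\end{equation}
The first identity shows that $\int\Gamma(f,u-k)=(\lambda-\lambda^0)\sum_if_i$ for $f$ supported in $B_r$. By Lemma~\ref{lem:cacc},
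\begin{equation}\label{e:energy}
r^{-d}\int_{B_{r/2}}\ee\prec\mathsf E^2\;.
\end{equation}
Taking $f=(y-x)^{\otimes2}$ and $f=y-x$ in \eqref{e:interp} gives
\begin{equation}\label{e:gradU}
|\Sigma-\Sigma^0|+|\nabla U|\prec\sqrt{\mm\,\ee}+\eps_r\;.
\end{equation}
The first claim follows from \eqref{e:mass} and \eqref{e:energy}.

Next we compare $U$ with a harmonic function. Let $\varphi$ be an even mollifier supported in $B_1$, let $f_0\in C_c^\infty(B_{r/4})$, and set $f=\varphi*f_0$. Subtracting the identities \eqref{e:weak} for the two solutions, with $\Delta$ the flat Laplacian, we obtain
$$\int U\Delta f=\int\phi\,(\Delta_g-\Delta)f+\int\av{\qq_f-\qq_f^0}_1+\int\Gamma(\qq_f^0,u-k)-(\lambda-\lambda^0)\sum_if(y_i)\;.$$
The first two integrands are $O_\prec(\eps_r|\nabla^2f|+\eps_rr^{-1}|\nabla f|)$. In the third we use that $\Lip(\qq^0_f)$ is bounded by $\ell\sup_{B(x,\ell)}|\nabla^2f|$, whose $L^2$ norm is $O_\prec(\|\nabla^2f_0\|_{L^2})$. The last term is $O_\prec(\rho^{-2}\|f_0\|_{L^1})$. By Poincar\'e's inequality, \eqref{e:mass} and \eqref{e:energy},
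$$\Big|\int(\varphi*U)\,\Delta f_0\Big|\prec r^{d/2}\,\mathsf E\,\|\nabla^2f_0\|_{L^2}=r^{d/2}\,\mathsf E\,\|\Delta f_0\|_{L^2}\;,$$
uniformly in $f_0$. The orthogonal complement of $\Delta C_c^\infty(B_{r/4})$ in $L^2(B_{r/4})$ consists of the harmonic functions. Hence the projection $H$ of $\varphi*U$ onto it satisfies $\|\varphi*U-H\|_{L^2(B_{r/4})}\prec r^{d/2}\mathsf E$. The bound on $\int H^2$ follows from the formula for $U$ in \eqref{e:interp}. In particular, $|\nabla H|\prec\mathsf E$ on $B_{r/6}$.

It remains to pass from $U$ to $u$. With $w=u-k-U$ we have $\pi=\pi^0e^{w/\tau}$, so that
$$\ee=\av w_1-\av w_0=\sum_i\pi_i^0\,w_i\,(e^{w_i/\tau}-1)\ge\sum_i\pi^0_i\,\frac{w_i^2}{\tau+|w_i|}\;.$$
Since $w\prec1$, this gives $\av{w^2}_0\prec\ee$. Finally,
$$\lambda^0|u_i-H(y_i)|\le\int\pi_i^0\,\big(|u_i-U|+|U-\varphi*U|+|\varphi*U-H|+|H-H(y_i)|\big)\;.$$
By \eqref{e:gradU} and \eqref{e:mass}, the second term contributes $O_\prec\big((\int_{B(y_i,2\ell)}\ee)^{1/2}+\eps_r\big)$. The other three have been estimated above. Squaring and summing over $i$ concludes the proof.
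\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Without a tilt we have $\mathsf N\prec1$, so \eqref{e:stress} is the case $r=\sqrt\rho$ of Lemma~\ref{lem:step}.

For \eqref{e:jet}, let $\theta=L^{-\eta}$, $\Theta=\theta^{-2-d/2}$ and $r_j=\theta^j\rho/8$. Let $J\le1/\eta$ be the first index with $r_J<\Theta$. For $j=0,\dots,J-1$ we apply Lemma~\ref{lem:step} on $B_{r_j}$, and add to the current tilt the first order Taylor polynomial $A_j$ of $H$ at the origin. Interior estimates for harmonic functions give
$$\sup_{B_{r_j}}|A_j|\prec\mathsf N_j+\eps_{r_j}\;,\qquad\mathsf N_{j+1}\prec\theta^2(\mathsf N_j+\eps_{r_j})+\theta^{-d/2}(\mathsf N_j/r_j+\eps_{r_j})\;.$$
The number of steps is bounded, so by induction $\mathsf N_j\prec1$ and all tilts are admissible. Since $\theta^{-d/2}/r_j\le\theta^2$ for $j<J$, a second induction gives $\mathsf N_j\prec\Theta\,\eps_{r_j}$. Thus $|\nabla A_j|\prec\Theta r_j\rho^{-2}$. As $L^\eta\le r_J<\Theta$, the function $A=\sum_jA_j$ has the required properties.
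\end{proof}

\section{Coherence of the Local Cost}\label{sec:coherence}

Proposition~\ref{prop:flat} has precision two, which is exactly the order of the term we are looking for. In this section we go beyond it by using curved models and by averaging.

\begin{lemma}\label{lem:hom}
Let $M$ have size $L$ and carry a standard sample. There is a deterministic $\sigma\prec1$ such that, for every ball of radius $r\in[L^{1/2},L]$,
$$\E\sup_a\Big|\int a:(\Sigma-\sigma g)\Big|+\E\sup_f\Big|\int f\,(\phi-\Phi)\Big|\prec r^dL^{-1/16}\;.$$
The suprema run over tensor fields and functions supported in that ball with $|a|+r|\nabla a|\le1$ and $|f|+r|\nabla f|\le1$.
\end{lemma}

\begin{proof}
Let $\rho=L^{1/8}$ and $s=L^{1/4}$, and choose frames measurably. Let $Z_q$ be the average of $\Sigma^0$ over $B_{\sqrt\rho/2}$ in the model $\TT_{q,\rho}$, viewed as a tensor at $q$. By the symmetries of the cubic torus, $\E Z_q=\sigma g$ with $\sigma$ independent of $q$. If $\dd(q,q')\ge C\rho$, then $Z_q$ and $Z_{q'}$ depend on the points in disjoint sets, and by \eqref{e:TV} their covariance is $O_\prec(\rho^dL^{-d})$.

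Let $a$ be deterministic and supported in a ball of radius $Cs$, with $|a|+s|\nabla a|\le1$. By \eqref{e:stress} and Fubini's theorem, $\int a:\Sigma=\int a(q):Z_q\,dq+O_\prec(s^dL^{-1/16})$. The last integral has variance $O_\prec(s^d\rho^d)$. Therefore
\begin{equation}\label{e:hom}
\E\Big|\int a:(\Sigma-\sigma g)\Big|\prec s^dL^{-1/16}\;.
\end{equation}
For the first supremum, take a partition of unity at scale $s$ and freeze the coefficients of $a$ in a smooth frame on each piece. This costs $O_\prec(r^ds/r)$, and \eqref{e:hom} applies to each piece.

For the second, let $t=s^2$ and $G=G_t(z,\cdot)$. By \eqref{e:green},
$$\av{\qq_G}=\tfrac12\nabla^2G:\Sigma+O_\prec\big((s+\dd(z,\cdot))^{-d-1}\big)\;.$$
Since $\int\Delta G=0$, we may replace $\Sigma$ by $\Sigma-\sigma g$ after integration. Applying \eqref{e:hom} to the pieces of $\nabla^2G$, we deduce from \eqref{e:rep} that $\E|P_t\phi-P_{t-1}\Phi|(z)\prec L^{-1/16}$. It remains to note that $\phi$ and $\Phi$ are $O_\prec(1)$, and that by \eqref{e:mollify} both $P_tf$ and $P_{t-1}f$ are within $Cr^ds/r$ of $f$ in $L^1$.
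\end{proof}

\begin{prop}\label{prop:coherence}
Let $M$ have size $L$ and carry $n=L^d$ points. Assume that $L^{9/10}\le R\le L/\log L$ and $L^{-3/2}\le\tau\le1$. If $\chi$ is smooth at scale $R$ and supported in $B_{R/10}$, then
$$\big|\cR_M(\chi)-\cR_{M_{p,R}}(\chi)\big|\le CR^{d-2-1/70}\;.$$
\end{prop}

\begin{proof}
Primes refer to $M_{p,R}$. Set $u=\psi-\psi'$ and $\delta=1/\lambda'-1$, so that $\E\delta=0$ and $\delta\prec R^{-2}$. We write $X\approx X'$ if $\E|X-X'|\prec R^{d-2-1/64}$.

\emph{Step 1: reconstruction of a smooth function.} Let $\rho=R/\log R$. For $q$ in a maximal $1$-separated subset of $B_{R/7}$, the two manifolds have the same flat model $\TT_{q,\rho}$. Subtracting the two bounds \eqref{e:jet} gives a function $A_q$, affine in the chart $\Xi_q$, such that $|\nabla^kA_q|\prec R^{-k}$ on $B(q,10\ell)$ for $k\le2$, and $u-A_q\prec R^{-2}$ at the sample points of this ball.

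These points are $\ell$-dense. For neighbouring $q,q'$ it follows that $A_q-A_{q'}$ and its first two derivatives are $O_\prec(R^{-2})$ near $q$. Gluing the $A_q$ with a partition of unity at scale one, we get a function $\bar u$ on $B_{R/8}$ with
\begin{equation}\label{e:ubar}
u_i-\bar u(y_i)\prec R^{-2}\;,\qquad|\nabla^k\bar u|\prec R^{-k}\quad(k\le2)\;.
\end{equation}
Let $\phi_s$, $\av\cdot_s$ and $\Gamma_s$ be built from $\psi'+su$. As in \eqref{e:interp}, $\phi'-\phi=\int_0^1\av u_s\,ds=\bar u+O_\prec(R^{-1})$.

\emph{Step 2: the trapezoidal rule.} The function $J(s)=\int\chi\phi_s$ has derivatives $-\int\chi\av u_s$ and $-\int\chi\,\Gamma_s(u)$. By \eqref{e:ubar}, $u(y)=\bar u(x)+\nabla\bar u(x)\cdot Y+e$, where $e\prec R^{-2}$ and hence $\Gamma_s(e)\prec R^{-4}/\tau$. By \eqref{e:grad}, $\Gamma_s(Y,Y)=g+\nabla\av Y_s+O_\prec(R^{-2})$. We integrate the middle term by parts and use \eqref{e:mass} and $\tau\ge R^{-5/3}$. This gives, uniformly in $s$,
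$$\int\chi\,\Gamma_s(u)=\int\chi|\nabla\bar u|^2+O_\prec(R^{d-2-1/6})\;.$$
The main term does not depend on $s$, so $J(1)-J(0)\approx-\frac12\int\chi(\av u_0+\av u_1)$. Furthermore,
$$\cD(\chi)-\cD'(\chi)=J(1)-J(0)-\delta\int\chi\phi'+\sum_i\chi(y_i)u_i\;.$$
By the constraints and Step 1, the last sum is
$$\frac12\int\big(\av{\chi u}_0+\av{\chi u}_1\big)+\frac{1-\lambda'}2\sum_i\chi(y_i)u_i\approx\frac12\int\big(\av{\chi u}_0+\av{\chi u}_1\big)+\frac\delta2\int\chi(\phi'-\phi)\;.$$
We conclude that
$$\cD(\chi)-\cD'(\chi)\approx\frac12\sum_{s\in\{0,1\}}\int\big\langle u(y)\big(\chi(y)-\chi(x)\big)\big\rangle_s\,dx-\frac\delta2\int\chi(\phi+\phi')\;.$$
Expanding by \eqref{e:ubar} and using $\av Y=-\nabla\phi$, we see that the integral with $s=1$ is, up to $O_\prec(R^{d-3})$,
\begin{equation}\label{e:expand}
\int\phi\,\Div(\bar u\nabla\chi)+\int\big(\tfrac12\bar u\nabla^2\chi+\nabla\bar u\otimes\nabla\chi\big):\Sigma\;.
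\end{equation}
For $s=0$ the same holds with $\phi'$ and $\Sigma'$.

\emph{Step 3: comparison with the linearised problem.} Let $V=\Phi'-\Phi$. The heat kernels at time one of the two manifolds agree on $B_{R/5}$ up to negligible terms. By \eqref{e:Phi}, $\Delta V=-\delta$ there, and so $|\nabla^kV|\prec R^{-k}$ on $B_{R/8}$. The difference $w=\bar u-V$ thus has the same derivative bounds as $\bar u$, and
$$w=(\phi'-\Phi')-(\phi-\Phi)+O_\prec(R^{-1})\;.$$
Let $\omega$ be a cut-off at scale $R$ which equals $1$ on $B_{R/10}$ and is supported in $B_{R/9}$. Testing with $\omega^2w$ and using Lemma~\ref{lem:hom} on both manifolds gives $\E\int\omega^2w^2\prec R^{d-1/16}$. An integration by parts gives $\int\omega^2|\nabla w|^2\prec R^{-2}\int\omega|w|$. Consequently,
$$\E\int\omega\,(|w|+R|\nabla w|)\prec R^{d-1/64}\;.$$
We may therefore replace $\bar u$ by $V$ in \eqref{e:expand}. By Lemma~\ref{lem:hom} we may then replace $\phi$ by $\Phi$ and $\Sigma$ by $\sigma g$, and likewise for the primed objects. The second integral in \eqref{e:expand} becomes $-\frac\sigma2\int\chi\Delta V=\frac{\sigma\delta}2\int\chi$. Altogether,
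$$\cD(\chi)-\cD'(\chi)\approx\frac12\int(\Phi+\Phi')\big(\Div(V\nabla\chi)+\chi\Delta V\big)+\frac{\sigma+\sigma'}4\,\delta\int\chi\;.$$
The last term has mean zero. By \eqref{e:polar} and \eqref{e:defL}, the first has mean $\cL(\chi)-\cL'(\chi)$.
\end{proof}

\section{Local Counterterms}\label{sec:counter}

We now show that $\cR$ is affine in the curvature. The only additional input is the following crude bound, proved in Section~\ref{sec:smooth}.

\begin{prop}\label{prop:smooth}
There is $K_0=K_0(d)$ with the following property. Consider the tori $(\TT,e^{th})$, $|t|\le1$, of a bounded family, dilated to size $L$ and with a fixed number of points. Let $\chi$ be smooth at scale $L$ and $\tau\ge L^{-2}$. Then $\cR(\chi)$ depends smoothly on the metric along finite dimensional spaces of $h$, and
$$|\partial_t^k\cR(\chi)|\le C_kL^{K_0}\tau^{-K_0k}\qquad\text{for all }k\ge1\;.$$
\end{prop}

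In the rest of this section, $M$ has size $L$ and carries $n=L^d$ points, and $\chi$ is smooth at scale $L$. We fix $\alpha=1/250$.

\begin{definition}
We say that the cost is homogeneous to precision $a$ if there are $K,\tau_0>0$ and numbers $\beta(n,\tau)$, none of them depending on the bounded family, on $M$ or on $\chi$, such that
\begin{equation}\label{e:prec}
\Big|\cR(\chi)-\beta(n,\tau)\int\chi\Big|\le C\tau^{-K}L^{d-a}\qquad\text{for }L^{-2}\le\tau\le\tau_0\;.
\end{equation}
\end{definition}

By Proposition~\ref{prop:apriori} this holds for $a=-1$. For the same reason, \eqref{e:prec} with $a\le2$ is automatic in the range $\tau\le L^{-1}$ if we take $\beta=0$ there and $K\ge3$.

\begin{prop}\label{prop:counter}
There are $K\ge1$ and $\tau_0>0$ such that, for $\frac12\le R/L^{1-\alpha}\le2$ and $L^{-1}\le\tau\le\tau_0$,
$$\cR(\chi)=\beta(n,R,\tau)\int\chi+\gamma(R,\tau)\int\chi\Scal+O\big(\tau^{-K}L^{d-2-\alpha/2}\big)\;.$$
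The numbers $\beta$ and $\gamma$ do not depend on $M$ or $\chi$, and $K$ depends only on $d$.
\end{prop}

\begin{proof}
Assume that the cost is homogeneous to some precision $a\in[-1,2)$, with exponent $K$. Fix $\eta>0$ and a smooth radial function $\varphi$ of integral one supported in $B_{1/10}$. For $N\in[R^d/2,2R^d]$, let $r_N(h)$ be the value of $\cR(R^{-d}\varphi(\cdot/R))$ on the torus $(\RR^d/R\mathbb Z^d,e^{h(\cdot/R)})$ with exactly $N$ points. Set $r_N=0$ for other $N$.

We first bound the derivatives of $F(t)=r_N(th)-r_N(0)$. Dilating the torus to volume $N$, and decreasing $\tau_0$ by a constant factor, we obtain from \eqref{e:prec} and \eqref{e:Lflat} that $\|F\|_\infty\le C\tau^{-K}R^{-a}$ on $[-1,1]$. Here we used that the volume form does not depend on $t$. The Landau--Kolmogorov inequality
$$\|F^{(j)}\|_\infty\le C_k\big(\|F\|_\infty+\|F\|_\infty^{1-j/k}\|F^{(k)}\|_\infty^{j/k}\big)$$
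and Proposition~\ref{prop:smooth}, with $k$ large depending on $\eta$, then give
\begin{equation}\label{e:B}
\|F'\|_\infty+\|F''\|_\infty\le CB\;,\qquad B:=\tau^{-K'}R^{-a+\eta}\;,\qquad K'=K+2K_0\;.
\end{equation}

Let $\varrho=R/L$. By Lemma~\ref{lem:chart}, $h_p=\varrho^2\theta_0\,\Omega(L^2\Rm_p)+\varrho^3h'$, where $h'$ is trace-free and bounded in $C^\infty$. Hence
$$r_N(h_p)=r_N(0)+R^2\,Dr_N(0)\big[\theta_0\,\Omega(\Rm_p)\big]+O(B\varrho^3)\;.$$
We average this over all frames at $p$. Every $O(d)$-invariant linear form on the space of algebraic curvature tensors is a multiple of the scalar curvature. The middle term therefore becomes $\gamma_N\Scal(p)$, where $\gamma_N=\gamma_N(R,\tau)$ is universal and $|\gamma_N|\le CBR^2$.

The function $\varphi_p=R^{-d}\varphi(\Xi_p^{-1}(\cdot)/R)$ does not depend on the frame. Let $N\sim\Bin(n,R^d/n)$ be the number of points of $M_{p,R}$, and set $\beta=\E r_N(0)$ and $\gamma=\E\gamma_N$. Since $R^{-2-1/70}\le CL^{-2-\alpha}$, Proposition~\ref{prop:coherence} gives
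\begin{equation}\label{e:germ}
\cR(\varphi_p)=\beta+\gamma\Scal(p)+O\big(B\varrho^3+L^{-2-\alpha}\big)\;.
\end{equation}

To assemble these local descriptions, write
$$\chi=\int_M\chi(p)\,\varphi_p\,dp+\varrho^2\tilde\chi\;.$$
Then $\int\tilde\chi=0$, because $\Xi_p$ preserves volume. Moreover, $\tilde\chi$ is smooth at scale $L$. Indeed, on the manifold of unit volume, the substitution $p=\exp_x(\varrho w)$ shows that the integral is a smooth function of $(x,\varrho)$ which is even in $\varrho$ and equals $\chi(x)$ at $\varrho=0$. Applying \eqref{e:prec} to $\tilde\chi$ and integrating \eqref{e:germ}, we find
\begin{equation}\label{e:boot}
\cR(\chi)=\beta\int\chi+\gamma\int\chi\Scal+O\big(\tau^{-K'}L^{d-a-\alpha+\eta}\big)\;.
\end{equation}

The curvature term in \eqref{e:boot} is $O(\tau^{-K'}L^{d-a-\alpha(2-a)+\eta})$. Choosing $\eta$ small, we conclude that the cost is homogeneous to precision $a+\alpha(2-a)/4$. Starting from $a=-1$, we reach $a=2-\alpha/4$ in finitely many steps.

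With this $a$ and $\eta=\alpha/4$, the error in \eqref{e:boot} is as claimed, and $|\gamma_N|\le C\tau^{-K'}L^{\alpha/2}$. By \eqref{e:TV}, taking $N$ to be Poisson with mean $R^d$ changes $\gamma$ by $O(\tau^{-K'}L^{\alpha/2-d\alpha})$. This can be absorbed into the error, and it removes the dependence of $\gamma$ on $n$.
\end{proof}

\section{Application to the Matching Cost}\label{sec:cost}

We can now prove the result announced in the introduction.

\begin{theorem}\label{thm:main}
For every $d\ge4$ there are constants $\beta_d,\gamma_d\in\RR$ and $\kappa>0$ with the following property. Let $M$ be a smooth closed connected Riemannian $d$-manifold of unit volume. Then $E_M(n)$ satisfies \eqref{e:main4} if $d=4$, and \eqref{e:main5} if $d\ge5$, with an implicit constant depending on $M$. For $d\ge5$, \eqref{e:main5} also holds almost surely for $W_2^2(\Vol,\frac1n\sum_i\delta_{y_i})$.
\end{theorem}

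On a manifold of size $L$, let $\cW$ be the minimum of $\int\frac12\dd^2$ over all couplings of $\Vol$ and $\lambda\sum_i\delta_{y_i}$. For $N=n=L^d$ we have $E_M(n)=2L^{-d-2}\,\E\cW$. The entropy term in $\cF_\tau$ lies between $-\tau L^d\log N$ and $0$, and $c\le\frac12\dd^2$ with equality for nearby points. Hence
\begin{equation}\label{e:taustar}
\cW-\cF_{\tau_*}\prec1\;,\qquad\tau_*:=L^{-d}\;.
\end{equation}
The next lemma shows that the effect of the temperature hardly depends on the geometry.

\begin{lemma}\label{lem:temp}
For a fixed number of points and $\tau\in[L^{-2},1]$ one has $\E|\cW-\cF_\tau|\prec L^d\tau^2$. If $N=n=L^d$ and $\tau\ge L^{-1}$, then there is a number $s(n,\tau)$, independent of $M$, such that
$$\E\cW-\E\cF_\tau-s(n,\tau)\prec\tau L^{d-2}\;.$$
\end{lemma}

\begin{proof}
Let $S(\tau)=-\int\pi_1\log\pi_1$. By the envelope theorem and exchangeability, $\partial_\tau\E\cF_\tau=-N\,\E S(\tau)$. Let $\mathsf r$ be the distance from $y_1$ to the nearest other sample point, so that $\E\,\mathsf r^{-2}\le C$. Put
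$$I=\int\pi_1(1-\pi_1)(1+|\log\pi_1|)\;.$$
Then $S\le I$, and the logarithm is at most $\log^2L$ unless $\pi_1$ is negligible. Moreover,
$$\pi_1(1-\pi_1)\le\mathsf r^{-2}\sum_j\pi_1\pi_j\,\dd(y_1,y_j)^2\le C\mathsf r^{-2}\tau\,\mm\;.$$
By \eqref{e:mass}, $\E I\prec\tau$. Integrating from $\tau_*$ to $\tau$ and using \eqref{e:taustar} gives the first claim.

For the second, let $\rho=L/\log L$ and consider the flat model centred at $y_1$. It consists of a point at the origin and $\Bin(n-1,\rho^d/n)$ independent uniform points, so its law does not depend on $M$. Given the number of points, it is a translate of a uniform sample. Proposition~\ref{prop:apriori} therefore applies to it, and hence so does Proposition~\ref{prop:flat}.

Let $\pi^0$ be the flat kernel tilted by the function $A$ of \eqref{e:jet}. A tilt only translates the kernel, so $S^0=-\int\pi_1^0\log\pi_1^0$ is unaffected by it. Near the origin, both $\psi-\psi^0-A$ and $c-c^0$ are $O_\prec(L^{-2})$. The exponents in the sums \eqref{e:gibbs} for the two kernels thus differ by at most $\zeta$, with $\zeta\prec L^{-2}/\tau$.

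For $\tau\ge L^{-3/2}$ we have $\zeta\le1$. Then $\pi_1$ and $\pi_1^0$ are comparable and $|\pi_1-\pi_1^0|\le C\zeta\pi_1(1-\pi_1)$, which gives $|S-S^0|\le C\zeta I$. It follows that $\E S-\E S^0\prec L^{-2}$. We integrate this from $L^{-3/2}$ to $\tau$, and use the first claim at temperature $L^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We include $M$ in $\mathcal G_0$, and take $N=n=L^d$.

\emph{Step 1: the curvature coefficient.} Let $\kappa_0=\alpha/(8K)$, with $K$ as in Proposition~\ref{prop:counter}. For $n\in[2^j,2^{j+1}]$ we apply Proposition~\ref{prop:counter} with $\chi=1$, $R=2^{j(1-\alpha)/d}$ and $\tau=2^{-2j\kappa_0/d}$, and we combine it with Lemma~\ref{lem:temp}. Since $\int\Scal=L^{d-2}\cS_M$ after dilation, every member of $\mathcal G_0$ satisfies
$$\E\cW=b(n)\,n+\cL(1)+\gamma^{(j)}\cS_ML^{d-2}+O(L^{d-2-\kappa_0})\;.$$
Here we may take $b(n)\,n$ to be the value of $\E\cW-\cL(1)$ on the flat torus. For $n=2^{j+1}$ this formula holds both with $j$ and with $j+1$. Applied to the sphere, it shows that $\gamma^{(j+1)}-\gamma^{(j)}=O(L^{-\kappa_0})$. So $\gamma^{(j)}$ may be replaced by its limit $\gamma$.

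\emph{Step 2: the leading coefficient.} Let $R=2^{j(1-\alpha)/d}$ again, and let $\cW(N)$ be the cost on the flat torus of size $R$ with $N\in[R^d/2,2R^d]$ points. By convexity of $\cW$ in the discrete measure, $\E\cW(N)$ is non-increasing in $N$.

Conversely, let $N\le N'$. Take the potentials of the first $N$ points at temperature $\tau_*$, and set $\psi_i=-\|\phi\|_\infty$ for the other points. This pair is admissible for the dual problem with $N'$ points. By Proposition~\ref{prop:apriori} and \eqref{e:taustar},
\begin{equation}\label{e:dual}
\cW(N')\ge\cW(N)-O_\prec(1+N'-N)\;.
\end{equation}
Since $\cW(N)\prec R^d$, the function $w(N)=NR^{-d}\,\E\cW(N)$ satisfies $w(N)-w(N')\prec1+|N-N'|$.

We now apply Proposition~\ref{prop:coherence} to the flat torus with $\tau=L^{-3/2}$. By translation invariance, both renormalised costs are multiples of $\int\chi$. With the first claim of Lemma~\ref{lem:temp} we obtain
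$$b(n)=R^{-d}\big(\E w(N)-\cL_R(1)\big)+O(L^{-2-\alpha})\;,\qquad N\sim\Bin(n,R^d/n)\;,$$
where $\cL_R$ refers to the torus of size $R$. Here $w(N)$ is within $O_\prec(R^{d/2})$ of a number depending only on $R$. By \eqref{e:TV}, two values of $b$ on $[2^j,2^{j+1}]$ therefore differ by $O(L^{-2-\alpha})+O_\prec(R^{d/2}L^{-d})$. This is $O(L^{-2-\alpha})$ because $d\ge4$. Summing over $j$, we get $b(n)=b+O(L^{-2-\alpha})$ for some constant $b$.

\emph{Step 3: the linearised cost.} Let $Z(t)=\sum_ke^{-t\Lambda_k}$, where the sum runs over the non-zero eigenvalues of $M$ with its unit volume metric. Then $2\cL(1)=L^2\int_T^\infty Z$ with $T=2L^{-2}$, and we have shown that
\begin{equation}\label{e:final}
E_M(n)=2bL^{-2}+2\gamma\,\cS_ML^{-4}+L^{-d}\int_T^\infty Z(t)\,dt+O(L^{-4-\kappa_0})\;.
\end{equation}
By \eqref{e:diag}, $Z(t)=(4\pi t)^{-d/2}(1+t\cS_M/6)+O(t^{2-d/2})$ for $t\le1$. If $d\ge5$, the integral in \eqref{e:final} is thus a universal combination of $L^{d-2}$ and $\cS_ML^{d-4}$, up to $O(L^{d-5})$. This proves \eqref{e:main5}.

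If $d=4$, put $a_1=\cS_M/(96\pi^2)$. There is a constant $Z_M$ such that
$$\int_T^\infty Z=\frac1{16\pi^2T}+a_1\log\frac1T+Z_M+O(T)\;,\quad\int_0^\infty t^{s-1}Z(t)\,dt=\frac{a_1}{s-1}+Z_M+O(s-1)\;,$$
the second identity being understood by analytic continuation. Dividing it by Euler's Gamma function shows that $K_M-Z_M$ is a universal multiple of $a_1$. Since $\log(1/T)=\frac12\log n-\log2$, this proves \eqref{e:main4}.

The constants $\beta_d$ and $\gamma_d$ are determined by the costs on the flat torus and on the sphere. They therefore do not depend on $\mathcal G_0$ or on the cut-offs.

\emph{Step 4: fluctuations.} The duality argument for \eqref{e:dual} shows that resampling one point changes $\cW$ by $O_\prec(1)$. By Burkholder's inequality, $\cW-\E\cW\prec L^{d/2}$. For $d\ge5$ this is at most $L^{d-2-1/2}$, and the Borel--Cantelli lemma gives the last claim.
\end{proof}

\begin{remark}
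The logarithm in \eqref{e:main4} comes from the coefficient of $t$ in \eqref{e:diag}. The same coefficient causes the curvature counterterm of the $\phi^3_4$ equation in \cite{HS23}. In dimension four all scales contribute equally to it, which is why its prefactor can be read off from the linearised problem. For $d\ge5$ the smallest scales dominate, and $\gamma_d$ involves the full non-linear problem.
\end{remark}

\section{Bounds on the Potentials}\label{sec:bounds}

It remains to prove Propositions~\ref{prop:apriori} and~\ref{prop:smooth}. Neither proof uses Sections~\ref{sec:models}--\ref{sec:cost}.

\subsection{The uniform bound}\label{sec:apriori}
We use \cite[Theorem~2]{GGHS20}. On a closed connected manifold of unit volume and dimension $d\ge3$, it states that for every $D$, with probability at least $1-CN^{-D}$, the volume measure can be mapped to the empirical measure of $N$ uniform points by a map which moves no point by more than $C(\log N/N)^{1/d}$. This is uniform over a bounded family, since its tori have the same volume form and comparable distances.

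\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $\ell=L^\eps$ with $\eps$ small. Outside an event of negligible probability, $\lambda\in[1/2,2]$, $\|\Phi\|_\infty\le\ell$, and there is a map $T$ from $\Vol$ to $\lambda\sum_i\delta_{y_i}$ with $\dd(x,Tx)\le\ell$. Put
$$m^2=\|\phi\|_\infty+\ell^2\;,\qquad a=\av{\dd^2}^{1/2}\;,$$
so that $|\nabla\phi|\le Ca$. The constraint $\lambda e^{-\psi_i/\tau}=\int e^{(\phi-c(\cdot,y_i))/\tau}$ gives $|\psi_i|\le\|\phi\|_\infty+C$. Thus $\pi_i(x)$ is negligible for $\dd(x,y_i)\ge Cm$, and $a\le Cm$. It suffices to show that $m\le C\ell^d$.

Comparison with $T$ gives $\int a^2\le CL^d\ell^2$. Since also $a\le CL$, Morrey's inequality with exponent $2d$ yields $\|\phi\|_\infty\le CL^{2-1/d}\ell^{1/d}$. In particular, $r:=\ell m$ is much smaller than $L$.

By \eqref{e:rep}, \eqref{e:green} and \eqref{e:mollify},
\begin{align}
|P_{m^2}\phi|(z)&\le C\ell+C\int\big(m+\dd(z,x)\big)^{-d}a(x)^2\,dx\;,\label{e:low}\\
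|\phi-P_{m^2}\phi|(z)&\le C\int\dd(z,x)^{1-d}e^{-\dd(z,x)^2/Cm^2}a(x)\,dx\;.\label{e:high}
\end{align}
Using $a^2\le Cma$ and \eqref{e:young}, we get
\begin{equation}\label{e:phir}
\|\phi\|_r\le C\ell+Cm\|a\|_r\log L\;.
\end{equation}

Let $\omega$ be a cut-off which equals $1$ on $B(z,r)$ and is supported in $B(z,2r)$. We have $c=\phi+\psi-\tau\log\pi$ and $-\av{\log\pi}\le\log N$. Also, $\psi(Tx)\le c(x,Tx)-\phi(x)$. Therefore
\begin{align*}
\int\av{\omega c}&\le\int\phi\av\omega+\lambda\sum_i\omega(y_i)\psi_i+Cr^d\log L\\
&\le\int\phi(x)\big(\av\omega(x)-\omega(Tx)\big)\,dx+Cr^d\ell^2\le\frac Cr\int_{B(z,3r)}|\phi|\,(a+\ell)+Cr^d\ell^2\;.
\end{align*}
The left-hand side controls $\int_{B(z,r/2)}a^2$. Taking the supremum over $z$, we obtain
$$\|a\|_r^2\le Cr^{-1}\|\phi\|_r(\|a\|_r+\ell)+C\ell^2\;.$$
We insert \eqref{e:phir}. As $mr^{-1}\log L=\ell^{-1}\log L$ is small, we find $\|a\|_r\le C\ell$, and hence $\|a\|_m\le C\ell^{1+d/2}$.

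Now \eqref{e:low} is at most $C\ell^{d+3}$. By H\"older's inequality with exponent $2d$, \eqref{e:high} is at most
$$Cm\|a\|_\infty^{1-1/d}\|a\|_m^{1/d}\le C\ell\,m^{2-1/d}\;.$$
Thus $m^2\le C\ell^{d+3}+C\ell\,m^{2-1/d}$, which implies $m\le C\ell^d$.
\end{proof}

\subsection{Dependence on the metric}\label{sec:smooth}
Throughout this subsection $N$ is fixed and $\tau\ge L^{-2}$. We begin with a Lipschitz estimate for the linearised equation.

\begin{lemma}\label{lem:lip}
Let $|b(x,y_i)|\le(1+\dd(x,y_i))^m$, and let $u\in\RR^N$ satisfy $\int\Gamma(f,u-b)=0$ for all $f\in\RR^N$. Then $|u_i-u_j|\le L^{C(m)}$ for every configuration of points. Furthermore, there is $K_1=K_1(d)$ such that, uniformly in $b$,
$$u_i-u_j\prec\tau^{-K_1}\big(1+\dd(y_i,y_j)\big)\;.$$
\end{lemma}

\begin{proof}
Let $U=\av u$ and $v=\av{(u-U)^2}^{1/2}=(\tau\Gamma(u))^{1/2}$. By \eqref{e:grad}, $\nabla U=\Gamma(u,Y)$. Hence $|\nabla U|\le CLv/\tau$ always, and $|\nabla U|\prec v/\tau$. If $\bar U$ is the mean of $U$, Poincar\'e's inequality gives
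$$\lambda|u_i-\bar U|\le\int\pi_i|u_i-U|+\int|U-\bar U|\le CL^2\tau^{-1}\int v\;.$$
Taking $f=u$ shows that $\int v^2\le\int\av{b^2}$. This proves the first claim. Since $\av{b^2}\prec1$, it also proves the second one for $\tau\le L^{-1/4}$.

Otherwise let $r=L^\eta\tau^{-2}$ with $\eta$ small, and $X=\|v\|_r$. We test the equation with the components of $f=\nabla_zG_r(z,\cdot)$. Since $\Gamma(f,u)=\nabla f\cdot\nabla U+\Gamma(\qq_f,u)$, we get
$$\nabla P_rU(z)=\int\Gamma(f,b)-\int\Gamma(\qq_f,u)\;.$$
By \eqref{e:green}, the two integrands are bounded in the sense of $\prec$ by $\tau^{-1}(\sqrt r+\dd(z,\cdot))^{-d}$ and by $\tau^{-1}(\sqrt r+\dd(z,\cdot))^{-d-1}v$. Thus \eqref{e:young} and \eqref{e:mollify} give
$$\|\nabla P_rU\|_r\prec\tau^{-1}(1+X/\sqrt r)\;,\qquad\|U-P_rU\|_r\prec\tau^{-1}\sqrt r\,X\;.$$
By Poincar\'e's inequality, for every $z$ there is a constant $a_z$ such that
\begin{equation}\label{e:osc}
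r^{-d}\sum_{y_i\in B(z,r)}(u_i-a_z)^2\le Cr^{-d}\int_{B(z,2r)}\big(v^2+|U-a_z|^2\big)\prec\tau^{-2}\big(r+\sqrt r\,X\big)^2\;.
\end{equation}
Applying \eqref{e:cacc} to $u-a_z$, we obtain $X\prec\tau^{-1}(1+X/\sqrt r)=\tau^{-1}+L^{-\eta/2}X$, and so $X\prec\tau^{-1}$. Now \eqref{e:osc} bounds the oscillation of $u$ on each ball of radius $r$ by $O_\prec(r^{1+d/2}/\tau)$. The claim follows by chaining, since $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
The volume form and the sample do not depend on $t$. The cost is smooth in the metric, with $|\partial_t^kc|\le C_k\dd^2$. By the implicit function theorem, so are the potentials.

Put $w=\log\pi=(\phi+\psi-c)/\tau$. Then $\partial_t^k\pi=\pi\,(w^{(k)}+B_k)$, where $B_k$ is a linear combination of products $w^{(k_1)}\cdots w^{(k_j)}$ with $j\ge2$, $k_i\ge1$ and $\sum_ik_i=k$. Differentiating the two constraints $k$ times and setting $b=c^{(k)}-\tau B_k$, we obtain
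$$\phi^{(k)}=-\av{\psi^{(k)}-b}\;,\qquad\int\Gamma(f,\psi^{(k)}-b)=0\quad\text{for all }f\in\RR^N\;.$$
Lemma~\ref{lem:lip} and induction on $k$ give
$$w^{(k)}(x,y_i)\prec\tau^{-(K_1+1)(2k-1)}\big(1+\dd(x,y_i)\big)^{2k}\;.$$
Since $\int\phi^{(k)}=0$, they also give $|\phi^{(k)}|+|\psi^{(k)}|\prec L\tau^{-2(K_1+1)k}$. By the first claim of Lemma~\ref{lem:lip}, these derivatives are bounded by a power of $L$ for every configuration. We may therefore differentiate under the expectation, and the required bound on $\E\cD(\chi)$ follows.

For $\cL(\chi)$, consider $A_t=-\Div(e^{-th(\cdot/L)}\nabla)$ on functions of mean zero. For complex $t$ within a fixed distance of $[-1,1]$, this is a holomorphic and uniformly sectorial family, whose form is comparable to that of $A_0$. Thus $A_t^{-1}$ has Schatten $d$-norm at most $CL^2$, while $A_t^de^{-2A_t}$ is uniformly bounded. By \eqref{e:defL}, $\cL(\chi)$ is holomorphic in $t$ and bounded by a fixed power of $L$. Cauchy's estimates complete the proof.
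\end{proof}

\end{document}
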